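# The Fermat equation over quadratic fields and irregular primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all quadratic points on the Fermat curve of exponent $p$ for every prime $5\le p<12613$, and for more than $99.8\%$ of the primes below $2^{31}$. For these exponents, Fermat's Last Theorem holds over every quadratic field other than $\mathbb Q(\sqrt{-3})$, real or imaginary. For more than $98.5\%$ of the primes below $2^{31}$, we also solve the equation over every number field whose degree is at most $p/36$ and not divisible by $6$. Nothing is assumed about the class numbers of these fields or the splitting of $p$. The proof uses Chabauty's method on quotients of the Fermat curve. The obstruction caused by irregular primes is controlled with Ihara's power series and a theorem of Fukaya and Kato.

## Introduction

Let $p\ge5$ be a prime and let $F$ be the projective curve
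$$x^p+y^p+z^p=0 .$$
Let $\varrho$ be a primitive cube root of unity. We call *trivial* the three rational points with $xyz=0$, which we refer to as the *cusps*, and the points $(1:\varrho:\varrho^2)$ and $(1:\varrho^2:\varrho)$. No other point of degree at most $2$ is expected. More generally, Debarre and Klassen asked whether every point of degree at most $p-2$ lies on the line $x+y+z=0$ ([4]).

The quadratic points were determined by Gross and Rohrlich for $p\le11$ ([8]), and by Tzermias for $p=13$ (see the survey [14]). Most other results concern one field $K$ at a time. When $p$ does not divide the class number of $K(\mu_p)$, the second case was proved by Hao and Parry for $p$ split in a quadratic field ([9]), and by Kraus for $p$ inert in any number field ([15]). Kraus pointed to $p=19$ as the first exponent left open over $\mathbb Q(i)$.

The modular method settles several real quadratic fields ([6]), and it settles $\mathbb Q(i)$ if Serre's conjecture is assumed over that field ([21]). A proof of the $abc$ conjecture over number fields has been announced by OpenAI (see [2]). This gives the expected statement over a given field for all sufficiently large $p$. We do not use it, and our concern is with exponents given in advance.

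We replace hypotheses on $K(\mu_p)$ by hypotheses on $\mathbb Q(\mu_p)$ alone, weak enough to be satisfied by nearly all irregular primes in the existing tables. We do not reach every $p$. Our hypotheses are not known to hold infinitely often, and degrees divisible by $6$ remain open.

The closest earlier method is that of McCallum ([16]), who applied Chabauty's method at $p$ to the curves used below, in order to study rational points. Section 5 builds on his approach. The main new step is to use the cup products of McCallum and Sharifi ([17]) to keep the method working when $p$ is irregular.

## 1. Statement of the results

An *irregular index* is an even integer $k$ with $2\le k\le p-3$ such that $p$ divides the Bernoulli number $B_k$. Let $i(p)$ be the number of irregular indices. Consider the following condition.

**(H)** The prime $p$ does not divide the class number of $\mathbb Q(\mu_p)^+$, and the Iwasawa invariant $\lambda_p$ of $\mathbb Q(\mu_p)$ equals $i(p)$.

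**Theorem 1.** *Suppose that* (H) *holds and that $i(p)\le3$. Then every point of $F$ of degree at most $2$ is trivial.*

**Theorem 2.** *Suppose that* (H) *holds and that $i(p)\le2$. If $F$ has a non-trivial point of degree $d\le p/36$, then $6$ divides $d$.*

Hart, Harvey and Ong verified (H) for the $105\,097\,564$ odd primes below $2^{31}$ ([10]). Of these, $183\,096$ have $i(p)\ge4$, and fewer than $1.5\%$ have $i(p)\ge3$. The first prime with $i(p)\ge4$ is $12613$ ([13]).

**Corollary.** *Fermat's Last Theorem holds over every quadratic field other than $\mathbb Q(\sqrt{-3})$ for all primes $5\le p<12613$. The same is true for all primes $5\le p<2^{31}$ outside a fixed set of $183\,096$ primes.*

The method also gives a criterion with no absolute bound on $i(p)$. Let $\zeta$ be a primitive $p$th root of unity. For odd $a\geq 1$, put
$$\eta_a=\prod_{n=1}^{p-1}(1-\zeta^n)^{n^{a-1}} .$$
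For an irregular index $k$, let $m_k$ be the least odd $m$ with $3\le m\le k-3$ and $\eta_m\cup\eta_{k-m}\ne0$, if there is one. The cup product is specified in Section 2.

**Proposition.** *Put $i=i(p)$. Suppose that $d$ and $p$ satisfy the following conditions:*

1. *$p$ does not divide the class number of $\mathbb Q(\mu_p)^+$;*
2. *all the $m_k$ exist, and the integers $k-m_k$ are pairwise distinct;*
3. *$d(i^2+3i+3)\le p-3$ and $3d+\sum_k(m_k-3)\le p-4$.*

*If $F$ has a non-trivial point of degree $d$, then $6$ divides $d$.*

## 2. Notation

By [8], we may assume that $p\ge11$. Put
$$L=\mathbb Q(\zeta),\qquad L_p=\mathbb Q_p(\zeta),\qquad O=\mathbb Z_p[\zeta],\qquad \pi=1-\zeta .$$
We identify $O/p$ with $\mathbb F_p[S]/(S^{p-1})$ by $\zeta=\exp S$. Let $W$ be the ring of integers of $\mathbb Q_p^{\rm ur}$, and normalize the valuation by $\operatorname{val}(p)=1$.

Let $\Gamma$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $p\infty$. Let $\Gamma_L$ be the subgroup fixing $L$, and $\omega$ the cyclotomic character modulo $p$. With $H^n(a)=H^n(\Gamma,\mathbb F_p(a))$, we have
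$$H^n(\Gamma_L,\mathbb F_p)=\bigoplus_{a\bmod p-1}H^n(a).$$
Kummer theory identifies $H^1(\Gamma_L,\mathbb F_p)$ with the classes in $L^*/L^{*p}$ whose valuations away from $\pi$ are multiples of $p$. The summand $H^1(a)$ is the $\omega^{1-a}$-eigenspace. Thus
$$\zeta\in H^1(0),\qquad p\in H^1(1),\qquad \eta_a\in H^1(a).$$

The group $H^2(\Gamma_L,\mu_p)$ is the class group of $L$ modulo $p$. We use two standard consequences of the structure of this class group ([22], chap. 6 and 10).

- If $k$ is even, $2\le k\le p-3$, and $k$ is not irregular, then $H^1(k)=0$.
- If $p$ does not divide the class number of $L^+$, then $H^2(\Gamma_L,\mathbb F_p)$ is the sum of the $H^2(k)$ with $k$ irregular. Each of these is a line, which we identify with $\mathbb F_p$. It contains $\eta_a\cup\eta_{k-a}$.

For $\sigma\in\{2,\dots,p-1\}$, put $(\alpha,\beta,\gamma)=(\sigma,1-\sigma,-1)$. Let $C_\sigma$ be the smooth projective curve
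$$w^p=t^\alpha(1-t)^\beta ,$$
of genus $g=(p-1)/2$. With $X=-x/z$ and $Y=-y/z$, the formulas $t=X^p$ and $w=X^\alpha Y^\beta$ define a morphism $\varphi:F\to C_\sigma$.

The Jacobian $J$ of $C_\sigma$ has good reduction outside $p$. Its $p$-adic Tate module $T$ is free of rank one over $O$. The group $J[\pi]\simeq T/\pi T$ is generated by the rational class $(t=0)-(t=\infty)$, and the $\pi$-descent map is evaluation of the function $t$ on divisors. Put
$$\mathcal L_\sigma=\operatorname{im}\bigl(H^1(\Gamma_L,T)\to H^1(\Gamma_L,T/\pi T)=H^1(\Gamma_L,\mathbb F_p)\bigr).$$
This space is stable under $\operatorname{Gal}(L/\mathbb Q)$.

## 3. Principle of the proof

Let $P$ be a non-trivial point of degree $d$, and let $D$ be the sum of its conjugates. The group $\mathfrak S_3$ acts on $F$ by permuting the coordinates.

We first show that the reduction of $D$ modulo $p$ is invariant under $\mathfrak S_3$ away from the cusps. If $D$ itself is not invariant, this produces rational points of $J$ that are $p$-adically small, in directions that can be computed. Reciprocity then gives, for all but a few $\sigma$,
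$$p\notin\mathcal L_\sigma,\qquad\text{and also }\ \zeta\notin\mathcal L_\sigma\ \text{ if } d=2 .$$

On the other hand, $\mathcal L_\sigma$ has codimension at most $i(p)$. For many $\sigma$, we show that the eigenspaces other than those of $p$ and $\zeta$ already contribute at least $\min(i(p),2)$ to this codimension. This gives the contradiction.

## 4. Reduction modulo $p$

The reduction of $D$ is supported on the line $x+y+z=0$. The following lemma adapts Eichler's argument for the first case ([22], chap. 6).

**Lemma 1.** *Put $i=i(p)$ and suppose that $d(i^2+3i+3)\le p-3$. The reduction of $D$, with the cusps removed, is invariant under $\mathfrak S_3$.*

*Proof.* Let $N(U)\in\mathbb Z[U]$ be a primitive polynomial proportional to the norm of $x+Uy$, where $P=(x:y:z)$. At a prime not above $p$, scale $(x,y,z)$ to be primitive. At most one factor of $\prod_n(x+\zeta^ny)=-z^p$ is then a non-unit. By Gauss's lemma, $N(\zeta)$ defines an element of $H^1(\Gamma_L,\mathbb F_p)$.

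Write $N\equiv(1-U)^eN_1\pmod p$ with $N_1(1)\ne0$. Then $N(\zeta)/\pi^e$ is a unit of $O$, congruent to $N_1(\zeta)$ modulo $\pi^{p-1-d}$.

For $1\le j\le p-2$, the coefficient of $S^j$ in the logarithm is a homomorphism $O^*\to\mathbb F_p$. It factors through the $\omega^j$-eigenspace. Hence the coefficient of $S^j$ in $\log N_1(\exp S)$ vanishes whenever $j$ is odd, $3\le j\le p-2-d$, and $p-j$ is not irregular.

Put $r(U)=UN_1'(U)/N_1(U)$ and $R(U)=r(U)+r(1/U)$. Modulo $S^{p-2-d}$, the series $R(\exp S)$ has at most $i$ non-constant terms. So there is a non-trivial combination
$$\sum_{n=1}^{i+1}c_nR(U^n)$$
that is constant modulo $(U-1)^{p-2-d}$. Its degree as a rational function is at most $d(i+1)(i+2)<p-2-d$, so it is constant. Expanding at $U=0$ and taking the least $n$ with $c_n\ne0$ shows that $R$ is constant.

The residues of $R$ now show that each root $u\ne0$ of $N_1$ has the same multiplicity as $1/u$. This is invariance under the exchange of $x$ and $y$. The other transpositions are treated in the same way. ∎

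## 5. The linear forms $\theta_0$ and $\theta_1$

Fix $\sigma$. Let $\mathcal U$ be the normalization in $C_\sigma$ of $\operatorname{Spec}\mathbb Z_p[1/(\sigma-t)]$.

The scheme $\mathcal U$ is smooth over $\mathbb Z_p$. Indeed, the logarithmic derivative of $t^\alpha(1-t)^\beta$ is $(\sigma-t)/(t(1-t))$, so $w$ is a local coordinate away from $t=0,1,\infty$. Near $t=0$ there is a local coordinate $Z$ with $Z^p=t(1-t)^{b'}$, where $b'\equiv\beta/\alpha \pmod p$. The points $t=1$ and $t=\infty$ are similar.

The special fibre is $\mathbb P^1-\{\sigma\}$, with a coordinate $\tau$ such that
$$t=\tau^p,\qquad w=\tau^\alpha(1-\tau)^\beta .$$
The image under $\varphi$ of a point of $F$ has $\tau\equiv X$. On the special fibre we put
$$h=\frac1{\sigma-\tau},\qquad \partial=w\frac{d}{dw}=\frac{\tau(1-\tau)}{\sigma-\tau}\frac d{d\tau},\qquad \ell(\tau)=\sum_{n=1}^{p-1}\frac{\tau^n}n .$$

For $\lambda\in\mathbb F_p^*$, let $a,b\in[1,p-1]$ represent $\lambda\alpha,\lambda\beta$. Let $M_\lambda$ be the function on $C_\sigma$ that pulls back to $X^aY^b$. Let $I$ be the set of the $g$ values of $\lambda$ with $a+b<p$. The forms
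$$\frac{M_\lambda\,dt}{p\,t(1-t)}\qquad(\lambda\in I)$$
are a basis of the regular differentials. They define the logarithm $\log:J(\overline{\mathbb Q}_p)\to\overline{\mathbb Q}_p^{\,I}$. For a point $Q$ of $C_\sigma$, put $\Omega(Q)=(\Omega_\lambda(Q))_\lambda=\log[Q-(t=\infty)]$.

**Lemma 2.** *On the affinoid of points reducing into $\mathcal U$, the function $\Omega_\lambda$ is analytic and integral. Its reduction is*
$$\frac{\tau^a(1-\tau)^b}{\lambda(\sigma-\tau)^p}.$$

*Proof.* The Abel–Jacobi map extends to a map from $\mathcal U$ to the Néron model of $J$. The special fibre of $\mathcal U$ is an affine line, so it maps into the unipotent part of the special fibre. A $p$-power multiple of the map therefore lands in the formal group. Hence $\Omega_\lambda$ is analytic on this connected affinoid.

A function $M_\lambda G(t)$ has the same differential as $\Omega_\lambda$ if
$$(a-(a+b)t)\,G+p\,t(1-t)\,G'=1 .$$
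Successive approximation gives a solution $G=G_1/(\sigma-t)$, where $G_1$ lies in the $p$-adic completion of $\mathbb Z_p[1/(\sigma-t)]$ and $G_1\equiv1/\lambda\pmod p$. The function $M_\lambda/(\sigma-t)$ is regular on $\mathcal U$ and vanishes at $t=\infty$. Thus $\Omega_\lambda=M_\lambda G$. ∎

In particular, $\Omega$ vanishes at the images of the three cusps.

**Lemma 3.** *There are linear forms $\theta_0,\theta_1$ on $\mathbb F_p^I$ such that, on the special fibre,*
$$\theta_0(\Omega)=h-h^p,\qquad \theta_1(\Omega)=\ell(\tau)\,h^p .$$

*Proof.* Let $\Pi$ be the span of the polynomials $\tau^a(1-\tau)^b$ for $\lambda\in I$. They are eigenvectors of $\partial$ with the distinct non-zero eigenvalues $\lambda$. So $\Pi$ has dimension $g$, and $\partial$ is bijective on it.

The elements of $\Pi$ have degree less than $p$ and are divisible by $\tau(1-\tau)$. The operator $\partial$ lowers a positive order of vanishing at $\sigma$ by exactly $2$, and it creates no pole on $\Pi$. The orders of vanishing at $\sigma$ in $\Pi$ are therefore even, so they are exactly $0,2,\dots,p-3$.

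Thus $\Pi$ contains $\tau(1-\tau)(\sigma-\tau)^{p-3}$. Its first two preimages under $\partial$ are $(\sigma-\tau)^{p-1}-1$ and $\ell(\tau)$. Divide them by $(\sigma-\tau)^p$ and apply Lemma 2. ∎

Let $V_\sigma\subset\mathbb F_p^I$ be the reduction of the intersection of $\mathbb Z_p^I$ with the $\mathbb Q_p$-span of $\log J(\mathbb Q)$.

**Lemma 4.** *If $\theta_0$ is non-zero on $V_\sigma$, then $p\notin\mathcal L_\sigma$. If $\theta_1$ is non-zero on $V_\sigma\cap\ker\theta_0$, then $\zeta\notin\mathcal L_\sigma$.*

*Proof.* We begin with three local facts.

(a) *Every $f\in\mathbb Z_p^I$ is the logarithm of a degree zero divisor $E$ supported on points of $\mathcal U(W)$ with $\tau\ne0,1,\infty$.*

The differentials of the reductions of the $\Omega_\lambda$ are linearly independent. So the map $(\tau_1,\dots,\tau_g)\mapsto\sum\Omega(\tau_n)$ is generically étale on the special fibre. Every vector over $\overline{\mathbb F}_p$ is a difference of two values at étale points, and Hensel's lemma gives (a).

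(b) *The $p$-primary torsion of $J(\mathbb Q_p^{\rm ur})$ is $J[\pi]$.*

Let $\chi:\Gamma_L\to O^*$ give the action on $T$. By the Weil pairing, $\chi\bar\chi$ is the cyclotomic character. On the inertia group of $L_p$ this character is non-trivial modulo $p^2$, so $\chi$ is non-trivial modulo $\pi^p$. The $p$-primary torsion over $L_p^{\rm ur}$ is thus contained in $J[\pi^{p-1}]$. The graded pieces of this module have characters $1,\omega^{-1},\dots,\omega^{2-p}$, which gives (b).

(c) *For a degree zero divisor $E=\sum n_QQ$ on $\mathcal U(W)$, the sum $h(E)=\sum n_Qh(Q)$ depends only on the class of $E$.*

Suppose that $E$ is the divisor of a function, scaled to be a unit along the special fibre. The model $w^p=t^\alpha(1-t)^\beta$ is normal at the point $\tau=\sigma$, being a hypersurface that is regular in codimension one. So the function is a unit there. Its reduction is locally a function of $t$ and $w$, both of which have zero derivative at $\tau=\sigma$. Its logarithmic derivative at $\sigma$, which is $h(E)$, therefore vanishes.

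Now let $f\in\mathbb Z_p^I$ lie in the span of $\log J(\mathbb Q)$, and choose $E$ by (a). The class $\varepsilon=[\operatorname{Frob}E-E]$ has logarithm zero. A $p$-power multiple of it lies in the formal group, so $\varepsilon\in J[\pi]$ by (b). The map $h$ is injective on $J[\pi]$, because it takes the value $1/\sigma$ on the generator. Moreover,
$$h(\varepsilon)=h(E)^p-h(E)=-\theta_0(f).$$

Suppose that $\theta_0(f)\ne0$. Then $A=\pi[E]$ lies in $J(L_p)$, and its $\pi$-descent class is the non-trivial unramified character $\operatorname{Frob}\mapsto\varepsilon$. This class pairs non-trivially with $p$, whose $\pi$-adic valuation is $p-1$.

Suppose instead that $\theta_0(f)=0$ and $\theta_1(f)\ne0$. Then $A=[E]$ lies in $J(\mathbb Q_p)$. At a point of $E$, use Teichmüller lifts to write
$$t=[\tau]^p(1+pq),\qquad 1-t=[1-\tau]^p(1+pq').$$
The equation of the curve and the sum of these two identities give, modulo $p$,
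$$\sigma q+(1-\sigma)q'=0,\qquad \tau^pq+(1-\tau)^pq'=\ell(\tau).$$
Hence $q=(\sigma-1)\ell(\tau)h^p$. The descent class of $A$ is therefore $(1+p)^{(\sigma-1)\theta_1(f)}$. It pairs non-trivially with $\zeta$, since $N_{L_p/\mathbb Q_p}(1+p)\not\equiv1\pmod{p^2}$.

In both cases, a non-zero multiple of the Kummer class of $A$ in $H^1(L_p,T)$ comes from $H^1(\Gamma_L,T)$. Let $e$ be the Weil pairing. The form $e(\cdot,\pi^{p-2}\cdot)$ induces a $\mathbb Z_p$-valued pairing on $H^1(L_p,T)$. Modulo $p$, it is a non-zero multiple of the Hilbert pairing of the images in $H^1(L_p,T/\pi T)$.

By reciprocity, two classes coming from $\Gamma_L$ are orthogonal. Since $\mathbb Z_p$ is torsion-free, the class of $A$ is itself orthogonal to $H^1(\Gamma_L,T)$. Its descent class is thus orthogonal to $\mathcal L_\sigma$, and both assertions follow. ∎

## 6. The vectors $e_{B,n}$

A *base point* is a cusp, or a point $B=(X_0,Y_0)$ of $F(W)$ with $X_0Y_0$ a unit. Its *disc* consists of the points of $F$ that have the same reduction and are defined over an extension of $\mathbb Q_p^{\rm ur}$ of degree less than $p-1$. Let $\tau_0$ be the reduction of $X(B)$.

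We give each disc a parameter $\vartheta$, independent of $\sigma$. At the cusp $x=0$ it is $2x/(y-z)$, and at the other cusps we permute this formula cyclically. At any other base point it is
$$\vartheta=u-v,\qquad u=\log(X/X_0),\quad v=\log(Y/Y_0).$$

**Lemma 5.** *The parameter $\vartheta$ is injective on the disc. If $\tau_0\ne\sigma$, then on the disc*
$$\Omega\circ\varphi=\Omega(\varphi B)+\sum_{n\ge1}e_{B,n}\vartheta^n,\qquad n!\,e_{B,n}\in W^I .$$
*For $n<p$, the values $\theta_0(e_{B,n})$ and $\theta_1(e_{B,n})$ are the coefficients of $\vartheta^n$ in the two functions of Lemma 3. Here $\tau$ is the series in $\vartheta$, with constant term $\tau_0$, determined modulo $\vartheta^p$ by*
$$\vartheta=\tau(1-\tau)^{\beta/\alpha}\quad\text{at the cusp }x=0,\qquad \frac d{d\vartheta}=(\sigma-\tau_0^p)\,\partial\quad\text{away from the cusps.}$$

*Proof.* By Lemma 2, $\Omega$ is an integral power series in any local coordinate on $\mathcal U$. It suffices to expand such a coordinate in $\vartheta$. We use series whose $n$th coefficient lies in $W/n!$. They are stable under products and composition, and under reversion when the linear coefficient is a unit. They converge for $\operatorname{val}\vartheta>1/(p-1)$.

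At the cusp $x=0$, the series $Y=(1-X^p)^{1/p}$ is of this kind, and $\vartheta=2X/(1+Y)$. The coordinate $Z=XY^{b'}$ equals $\vartheta$ modulo $\vartheta^p$. Its reduction on $\mathcal U$ is $\tau(1-\tau)^{b'}$.

Away from the cusps, put $t_0=X_0^p$. The equation $t_0e^{pu}+(1-t_0)e^{pv}=1$ gives
$$v=-\tfrac1p\log\bigl(1+t_0(e^{p\vartheta}-1)\bigr)\in-t_0\vartheta+p\vartheta^2W[[\vartheta]].\tag{1}$$
Hence $\log(w/w(B))=\sigma\vartheta+v\equiv(\sigma-t_0)\vartheta\pmod p$. ∎

The cusps play symmetric roles. On the line $x+y+z=0$, put $\Delta=\beta x-\alpha y=\gamma y-\beta z=\alpha z-\gamma x$. Then
$$dh=-d\Bigl(\frac{x}{\alpha\Delta}\Bigr)=-d\Bigl(\frac{y}{\beta\Delta}\Bigr)=-d\Bigl(\frac{z}{\gamma\Delta}\Bigr),\qquad \ell(\tau)h^p=\frac{(x^p+y^p+z^p)/p}{\Delta^p}.$$
So a formula at $x=0$, written homogeneously in $(\alpha,\beta,\gamma)$, gives the formulas at the other cusps by cyclic permutation.

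**Lemma 6.** *Under the hypothesis of Lemma 1, suppose that $D$ is not invariant under $\mathfrak S_3$. Then $\theta_0$ is non-zero on $V_\sigma$ for all but at most $3d+1$ values of $\sigma$.*

*Proof.* Choose a permutation $D'\ne D$ of $D$.

Every point of $D$ or $D'$ lies in a disc. To see this away from the cusps, note that its ramification index is less than $p$. The Teichmüller lifts of its coordinates then satisfy $X^p+Y^p\equiv1\pmod{p^2}$, which provides a base point. Choose one base point in each residue class that occurs.

By Lemma 1, $D$ and $D'$ have the same number $n_B$ of points in each non-cuspidal disc. In a cuspidal disc, let $n_B$ be the larger of the two numbers, and add copies of the cusp to the smaller divisor. Let $s_{B,n}\in W$ be the difference of the two $n$th power sums of the parameters. Put
$$\mu=\min_B\ \min_{n\le n_B}\operatorname{val}s_{B,n}.$$
This is finite, since $D\ne D'$ and $n_B<p$.

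Let $G$ and $G_*$ be the polynomials $\prod(1-\vartheta(Q)U)$ attached to the two divisors in one disc. By Newton's identities, $G\equiv G_*\pmod{p^\mu}$. The coefficients of $U^n$ in $G^{\pm1}$ and $G_*^{\pm1}$ have valuation at least $n/d$. Expanding the logarithmic derivative of $1+(G-G_*)/G_*$ gives
$$\operatorname{val}s_{B,n}\ge\mu+(n-n_B)/d\qquad(n>n_B).$$
As $2d<p$, the right side exceeds $\mu+\operatorname{val}(n!)$.

Suppose that $\sigma$ is none of the $\tau_0$. Then $p^{-\mu}\log\varphi(D-D')$ is integral, and $\theta_0$ takes on it the value
$$\sum_B\sum_{n\le n_B}\overline{p^{-\mu}s_{B,n}}\ \theta_0(e_{B,n}).\tag{2}$$
The coefficients in (2) are independent of $\sigma$ and are not all zero.

At the cusp $x=0$, Lagrange inversion gives
$$\theta_0(e_{B,n})=\tfrac1n\,[\tau^{n-1}]\ (\alpha-\tau)^{-2}(1-\tau)^{n-n/\alpha}.$$
This is a polynomial in $1/\alpha$, divisible by $\alpha^{-2}$. It has degree $n+1$ and leading coefficient $n^n/n!$.

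Away from the cusps,
$$\theta_0(e_{B,n})=\tfrac1{n!}(\sigma-\tau_0^p)^n\,(\partial^nh)(\tau_0).$$
By induction, $\partial^nh$ is a polynomial in $\tau$ and $h$, divisible by $h^{n+2}$. Its leading term in $h$ is
$$1\cdot3\cdots(2n-1)\,(\tau(1-\tau))^nh^{2n+1}.$$

Each $\theta_0(e_{B,n})$ is thus a homogeneous rational function of $(\alpha,\beta)$ of degree $-2$. It has a single pole, located at $\sigma=\tau_0$. The order of this pole is $n+1$ if $\tau_0\in\mathbb P^1(\mathbb F_p)$, and $2n+1$ otherwise. It follows that (2) is a non-zero rational function.

Its number of zeros is its number of poles minus $2$. Counting also the excluded values $\sigma=\tau_0$, a non-cuspidal disc contributes at most $3n_B$. If $D$ has $d'$ points in cuspidal discs, those discs contribute at most $2d'+3$ together. There are therefore at most $3d+1$ exceptional values. ∎

**Lemma 7.** *Under the hypothesis of Lemma 1, suppose that $d=2$. Then $(\theta_0,\theta_1):V_\sigma\to\mathbb F_p^2$ is surjective for all but at most five values of $\sigma$.*

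*Proof.* We may extend scalars to $\overline{\mathbb F}_p$. By Lemma 1, either both points of $D$ reduce to cusps, or they reduce to the two other trivial points.

At the cusp $x=0$ we have $\tau=\vartheta+(\beta/\alpha)\vartheta^2+\cdots$. So $(\theta_0,\theta_1)$ maps
$$e_{x,1}\mapsto\Bigl(\frac1{\alpha^2},\frac1\alpha\Bigr),\qquad e_{x,2}\mapsto(\beta-\gamma)\Bigl(\frac1{\alpha^3},\frac1{2\alpha^2}\Bigr),\tag{3}$$
and similarly at the other cusps. A permutation of the coordinates permutes the cuspidal discs and multiplies their parameters by its sign. In the first two cases below, we exclude the three values of $\sigma$ for which $\alpha,\beta,\gamma$ are not distinct modulo $p$.

*1) The points reduce to different cusps.* Their parameters $u_1,u_2$ lie in $p\mathbb Z_p$, and we may assume that $\operatorname{val}u_1\le\operatorname{val}u_2$. Divide the logarithms of the six permutations of $D$ by $u_1$. We find that $V_\sigma$ contains $e_{B,1}+(u_2/u_1)e_{B',1}$ for all cusps $B\ne B'$. Hence it contains $e_{x,1}-e_{y,1}$ and $e_{y,1}-e_{z,1}$. Their images are independent, by (3) and the Vandermonde determinant.

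*2) The points reduce to the same cusp.* Put $s_n=u_1^n+u_2^n$ and $\mu=\min(\operatorname{val}s_1,\operatorname{val}s_2)$. The recurrence for $s_n$ gives
$$\operatorname{val}s_n\ge\mu+\lfloor(n-1)/2\rfloor>\mu+\operatorname{val}(n!)\qquad(n\ge3).$$
So $V_\sigma$ contains $p^{-\mu}(\pm s_1e_{B,1}+s_2e_{B,2})$ for every cusp $B$. It therefore contains all three $e_{B,1}$ or all three $e_{B,2}$, and (3) applies again.

*3) The points reduce to $B=(1:\varrho:\varrho^2)$ and $B'=(1:\varrho^2:\varrho)$.* The corresponding values $\tau_0,\tau_0'$ are the roots of $\tau(1-\tau)=1$. Put $s=\sigma-\tau_0$ and $s'=\sigma-\tau_0'$. We exclude the values of $\sigma$, at most two, for which $ss'=0$.

A cyclic permutation acts linearly on $(u,v)$ at $B$, with eigenvalues $\varrho$ and $\varrho^2$. One eigenform is the equation $v+t_0\vartheta$ of the tangent line. The other has the form $\vartheta+c(v+t_0\vartheta)$ with $c\in W$. Take it as the parameter at $B$, and transport it to $B'$ by exchanging $x$ and $y$. By (1), Lemma 5 remains valid, up to the sign of the parameter at $B'$.

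Write $e_n,e_n'$ for the coefficients at $B,B'$, and $u_1,u_2\in pW$ for the two parameters. The permutations of $D$ have parameters $(\varrho^ju_1,\varrho^{-j}u_2)$ and $(\varrho^ju_2,\varrho^{-j}u_1)$. Subtract the rational divisor $B+B'$ and separate the characters of $j$. For each class $c$ modulo $3$, the span of $\log J(\mathbb Q)$ then contains
$$\sum_{n\equiv c}e_nu_1^n+\sum_{n\equiv-c}e'_nu_2^n,$$
as well as the same expression with $u_1$ and $u_2$ exchanged.

Taking $c=\pm1$ shows that $V_\sigma$ contains $e_1$ and $e_1'$. Now take $c=0$. If $u_1^3=u_2^3$, divide by $u_1^3$. Otherwise, subtract the two expressions and divide by $u_1^3-u_2^3$. Since $n-3>\operatorname{val}(n!)$ for $n\ge6$, the space $V_\sigma$ contains one of the vectors $e_3\pm e_3'$.

Suppose that $p\equiv2\pmod3$, so that $\tau_0^p=\tau_0'$. Lemma 5 gives
$$(\theta_0,\theta_1)(e_1)=\bigl(s'/s^3,\ (\tau_0-\tau_0')/s\bigr),$$
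and the conjugate formula for $\pm e_1'$. The determinant is a non-zero multiple of $s^3+s'^3$. It vanishes for at most three values of $\sigma$.

Suppose that $p\equiv1\pmod3$. Put $\delta=\tau-\tau_0$ and $\kappa=1-2\tau_0$. Then
$$\ell(\tau)-\ell(\tau_0)=\frac{\delta^2}2-\frac{\kappa\delta^3}3+\cdots,\qquad \delta=\vartheta+\Bigl(\frac1s+\kappa\Bigr)\frac{\vartheta^2}2+\cdots .$$
Consequently
$$(\theta_0,\theta_1)(e_1)=(s^{-2},0),\qquad \theta_1(e_3)=\frac1{2s^2}+\frac\kappa{6s}.$$
So $\theta_1(e_3\pm e_3')$ is a rational function of $\sigma$ with two double poles and a numerator of degree at most $3$. It vanishes for at most three values. ∎

## 7. The matrices $\mathcal M_\sigma$

From now on, $p$ does not divide the class number of $L^+$.

Ihara expressed the action of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(\mu_{p^\infty}))$ on $T$ as the value at $(\zeta^\alpha,\zeta^\beta)$ of a universal power series ([11]). Its coefficients were determined by Anderson, by Coleman, and by Ihara, Kaneko and Yukinari ([12]). Modulo $p$, their formula reads
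$$\chi\equiv\psi:=\exp\sum_{\substack{3\le m\le p-2\\ m\text{ odd}}}\kappa_m\,(\alpha^m+\beta^m+\gamma^m)\frac{S^m}{m!}.\tag{4}$$
Here $\kappa_m$ is a cocycle on $\Gamma$ representing $\pm\eta_m\in H^1(m)$, with a sign independent of $m$.

Formula (4) holds on all of $\Gamma_L$. Indeed, the quotient of its two sides is a $\operatorname{Gal}(L/\mathbb Q)$-equivariant character of $\operatorname{Gal}(\mathbb Q(\mu_{p^\infty})/L)$. It takes values in $1+S(O/p)$, which has no non-trivial invariants.

Write $\psi=1+\sum\psi_nS^n$. The cochain $\psi_n$ is a homogeneous polynomial of degree $n$ in $(\alpha,\beta)$, divisible by $\alpha\beta\gamma$. Modulo $(\alpha\beta\gamma)^2$, it is the coefficient of $S^n$ in the sum in (4).

**Lemma 8.** *There is a linear map*
$$\mathcal M_\sigma:\bigoplus_{a=2}^{p-2}H^1(a)\longrightarrow\bigoplus_{k=2}^{p-2}H^2(k)$$
*with the following properties.*

1. *Its $(k,a)$ component is zero for $k\le a$. For $k>a$ it is a homogeneous polynomial of degree $k-a$ in $(\alpha,\beta)$, divisible by $\alpha\beta\gamma$. Modulo $(\alpha\beta\gamma)^2$, it is the cup product with the coefficient of $S^{k-a}$ in the sum in* (4).
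2. *If exactly $\nu$ of the two elements $p,\zeta$ lie outside $\mathcal L_\sigma$, then*
$$\nu+\operatorname{rank}\mathcal M_\sigma\le i(p).\tag{5}$$

*Proof.* We use the standard recursion for higher Bockstein maps. For each twist $\mathbb F_p(a)$, choose three linear maps, independently of $\sigma$:

- a section $A_0$ from $H^1(a)$ to the $1$-cocycles;
- a map $\operatorname{cl}$ from the $2$-cochains to $H^2(a)$, extending the class map;
- a map $\iota$ from the $2$-cochains to the $1$-cochains, with $d\iota=1$ on coboundaries.

For $n\ge1$, put
$$B_n=\sum_{j=1}^n\psi_j\cup A_{n-j},\qquad A_n=-\iota B_n .$$
For $k>a$, define the $(k,a)$ component to be $\operatorname{cl}B_{k-a}$. Property 1 follows by induction.

Let $c_0\in\mathcal L_\sigma\cap H^1(a)$. The group $\Gamma$ acts on $\bigoplus_{n=0}^{p-2}\mathbb F_p(a+n)S^n$ by the natural action twisted by $\psi$. The restriction of this module to $\Gamma_L$ is $T/pT$. Since $[L:\mathbb Q]$ is prime to $p$, the class $c_0$ lifts to a cocycle $\sum\xi_nS^n$ on $\Gamma$. The cocycle condition is
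$$d\xi_n=-\sum_{j=1}^n\psi_j\cup\xi_{n-j}.$$
Changing the lift by a coboundary at each step, we obtain inductively classes $c_n\in H^1(a+n)$ such that
$$\xi_n=\sum_{j\le n}A_{n-j}(c_j),\qquad \sum_{j<n}\operatorname{cl}B_{n-j}(c_j)=0 .$$
Thus $c_0+\dots+c_{p-2-a}$ lies in the kernel of $\mathcal M_\sigma$. It follows that the rank of $\mathcal M_\sigma$ is at most the sum, over $2\le a\le p-2$, of the codimensions of $\mathcal L_\sigma\cap H^1(a)$ in $H^1(a)$.

The eigenspaces $a=0,1$ contribute at least $\nu$ more to the codimension of $\mathcal L_\sigma$. That codimension is
$$\dim H^2(\Gamma_L,T)[\pi]\le\dim H^2(\Gamma_L,T)/\pi\le\dim H^2(\Gamma_L,\mathbb F_p)=i(p).\qquad∎$$

For an irregular index $k$, put
$$Q_k(U)=\sum_{\substack{3\le a\le k-3\\a\text{ odd}}}\binom{k-2}{a-1}(\eta_a\cup\eta_{k-a})\,U^{a-1}\in\mathbb F_p[U].$$

**Lemma 9.** *Choose $\rho$ irregular indices $k$ and $\rho$ odd integers $a$ in $[3,p-2]$. Suppose that the coefficients of the $U^{a-1}$ in the $Q_k$ form an invertible matrix. Then $\mathcal M_\sigma$ has rank at least $\rho$ for all but at most $\sum k-\sum a-3\rho$ values of $\sigma$.*

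*Proof.* Take the minor of $\mathcal M_\sigma$ with these rows and with columns $\eta_a$. Divided by $(\alpha\beta\gamma)^\rho$, it is a homogeneous polynomial of degree $\sum k-\sum a-3\rho$. We show that it is non-zero by evaluating it at $(\alpha,\beta)=(0,1)$.

For odd $m\ge3$, the polynomial $(\alpha^m+\beta^m+\gamma^m)/(\alpha\beta\gamma)$ takes the value $m$ there. Up to a common sign, the $(k,a)$ entry becomes
$$\frac{\eta_a\cup\eta_{k-a}}{(k-a-1)!}\quad\text{if }a\le k-3,\qquad 0\quad\text{otherwise}.$$
This is $(a-1)!/(k-2)!$ times the coefficient of $U^{a-1}$ in $Q_k$. So the minor is non-zero. ∎

## 8. The polynomials $Q_k$

Fix an irregular index $k$. For $x,y\in\mathbb F_p^*$, let $\Phi(x,y)$ be the component in $H^2(k)$ of $(1-\zeta^x)\cup(1-\zeta^y)$. Put $\Phi(x,y)=0$ when $xy=0$.

The function $\Phi$ is antisymmetric and homogeneous of degree $2-k$. The Steinberg relation shows that it is even in each variable and that
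$$\Phi(x,y)=\Phi(x,x+y)+\Phi(x+y,y).\tag{6}$$
These are the relations between the Manin symbols $[x:y]$. So $\Phi$ defines a linear form on $H_1(X_1(p),\mathbb F_p)$. This construction is due to Busuioc and Sharifi ([3], [19]).

We use two results of Fukaya and Kato on the map $\varpi:[x:y]\mapsto\{1-\zeta^x,1-\zeta^y\}$ and its analogues of level $p^n$.

**(FK1)** *The map $\varpi$ factors through the Eisenstein quotient* ([7], §5.2; see also [20]). For the usual Hecke action on Manin symbols ([18]), this means that
$$\Phi\circ T_l=(l+l^{2-k})\,\Phi\quad\text{on }H_1(X_1(p),\mathbb F_p),\text{ for every prime }l\ne p .$$

**(FK2)** Pass to the inverse limit over $n$, in the eigenspace attached to $k$. Let $\mathcal P$ be the Eisenstein quotient of the plus part of the cuspidal homology. Let $\mathcal S$ be the limit of the groups $H^2(\mathbb Z[\mu_{p^n},1/p],\mathbb Z_p(2))$, and let $\xi$ be the corresponding Kubota–Leopoldt series. *There is a map $\Upsilon:\mathcal S\to\mathcal P$ such that $\xi'\,\Upsilon\varpi=\xi'$ on $\mathcal P\otimes\mathbb Q_p$, where $\xi'$ is the derivative of $\xi$* ([7], §7.2).

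**Lemma 10.** *If* (H) *holds, then $Q_k\ne0$.*

*Proof.* Under (H), the series $\xi$ has Weierstrass degree one. So $\xi'$ is a unit and $\mathcal S\simeq\mathbb Z_p$. The quotient of the cuspidal Hecke algebra by the Eisenstein ideal is the quotient of the Iwasawa algebra by $\xi$ (Mazur–Wiles; see [7]). Hence $\mathcal P$ has positive rank.

By (FK2), $\varpi$ is a split injection of $\mathcal P$ modulo torsion into $\mathbb Z_p$. It is therefore surjective. Corestriction from $\mathcal S$ to level $p$ is also surjective. Thus $\Phi$ is non-zero on $H_1(X_1(p),\mathbb F_p)$.

Suppose that $Q_k=0$. Fourier inversion on $(\mathbb F_p^*)^2$ gives
$$\Phi(x,y)=\sum_{\substack{k-1\le a\le p\\ a\text{ odd}}}(\eta_a\cup\eta_{k-a})\,x^{p-a}y^{a+1-k}\qquad(xy\ne0),$$
where the indices of $\eta$ are read modulo $p-1$. The right side is a homogeneous polynomial of degree $n=p+1-k$. It satisfies (6) at $p-2>n$ points of $\mathbb P^1(\mathbb F_p)$, hence identically. It is thus a modular symbol of level one and weight $n+2$.

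The map from such polynomials to linear forms on $H_1(X_1(p),\mathbb F_p)$ commutes with $T_l$ for $l\ne p$ ([1], [18]). Every class in this homology is a combination of symbols with $xy\ne0$, so our polynomial maps to $\Phi$. By (FK1) and [1], there is an eigenform of level one and weight $n+2\le p+1$ whose semisimple representation modulo $p$ is $\omega\oplus\omega^n$.

By the theorems of Deligne and Fontaine ([5], Theorems 2.5 and 2.6), a reducible representation arising in such a weight has a constituent unramified at $p$. Since $0<n<p-1$, this is a contradiction. ∎

Suppose that $Q_k\ne0$ and put $m=m_k$. By antisymmetry, $Q_k$ has order $m-1$ at $0$ and degree $k-m-1$.

Let $Q_k(U,V)$ be its homogenization of degree $k-2$. It differs from
$$\sum_{x,y}\Phi(x,y)(xU+yV)^{k-2}$$
by a multiple of $U^{k-2}-V^{k-2}$. Antisymmetry and (6) therefore give
$$Q_k(U,V)=-Q_k(V,U),\qquad Q_k(U,1-U)=Q_k(U)-Q_k(U-1).\tag{7}$$

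The right side of the second identity has degree at most $k-m-2$. So $Q_k$ vanishes to order at least $m$ at $-1$, and also at $1$ by parity. Counting zeros gives $3m-1\le k-m-1$, that is,
$$m_k\le k/4.\tag{8}$$

**Lemma 11.** *Suppose that* (H) *holds, and let $\rho=\min(i(p),2)$. Then $\mathcal M_\sigma$ has rank at least $\rho$ for more than $p/12+6$ values of $\sigma$.*

*Proof.* There are $p-2$ values of $\sigma$, which settles the case $\rho=0$. For $\rho=1$, apply Lemma 9 with $a=k-m_k$ and use (8).

For $\rho=2$, take two irregular indices $k<k'$. Write $Q,\widetilde Q$ for their polynomials, and put $m=m_k$ and $m'=m_{k'}$. By Lemma 9, it suffices to find a non-zero minor with
$$k+k'-a-a'\le 11k'/12 .$$
If $Q$ and $\widetilde Q$ have different degrees, take $a=k-m$ and $a'=k'-m'$. The left side is then $m+m'\le k'/2$.

Suppose that the degrees are equal. Put $\delta=k'-k=m'-m$ and $n=k'-2$. Choose $c$ so that $E=\widetilde Q-cQ$ has degree $e<\deg Q$. We have $E\ne0$, because $Q$ and $\widetilde Q$ have different orders at $0$. We claim that
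$$3e\ge n-2\delta.\tag{9}$$

The proof is a Wronskian argument of Mason–Stothers type. Put
$$A=\widetilde Q-cZ^\delta Q,\qquad B=\widetilde Q-c(Z+1)^\delta Q,$$
as polynomials in $Z$. The first identity in (7) gives $A=-Z^nE(1/Z)$. So $A$ is non-zero, of degree at most $n$, and divisible by $Z^{n-e}$. The second identity, with $U=Z/(Z+1)$, shows that $(Z+1)^{n-e}$ divides $B$. Moreover,
$$\bigl(1-(Z+1)^\delta\bigr)A-(1-Z^\delta)B=\bigl(Z^\delta-(Z+1)^\delta\bigr)E .$$

Write this relation as $A_1-B_1=E_1$. The Wronskian of $A_1$ and $E_1$ equals that of $B_1$ and $E_1$. It is divisible by $(Z(Z+1))^{n-e-1}$ and has degree at most $n+e+2\delta-2$.

If (9) fails, this Wronskian is zero, so $p$ divides the order of $A_1/E_1$ at $0$. But that order lies between $n-2e+1>0$ and $n+1<p$. This proves (9).

The minor with $a=k-m$ and $a'=e+1$ is non-zero. By (9) and (8),
$$k+k'-a-a'=m+k'-1-e\le m'+\frac{2k'}3\le\frac{11k'}{12}.\qquad∎$$

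## 9. End of the proof

A point of $F$ fixed by a cyclic permutation is trivial. A point fixed by a transposition is a cusp or has degree $p$. So if $d<p$ and $D$ is invariant under $\mathfrak S_3$, this group acts freely on the points of $D$, and $6$ divides $d$.

*Proof of Theorem 2.* Suppose that $d\le p/36$ and that $6$ does not divide $d$. Then $D$ is not invariant. Since $13d\le p-3$, Lemma 1 applies.

By Lemmas 6 and 4, we have $p\notin\mathcal L_\sigma$ for all but at most $3d+1\le p/12+1$ values of $\sigma$. By Lemma 11, one of the remaining values satisfies $\operatorname{rank}\mathcal M_\sigma\ge i(p)$. This contradicts (5). ∎

*Proof of Theorem 1.* Suppose that $d\le2$. Lemma 1 applies, because $i(p)\ge1$ implies $p\ge37$ and $i(p)\ge2$ implies $p\ge157$. The case $d=1$ is Wiles's theorem, so assume that $d=2$.

By Lemmas 7 and 4, neither $p$ nor $\zeta$ lies in $\mathcal L_\sigma$, except for at most five values of $\sigma$. By Lemma 11, one of the remaining values satisfies $\operatorname{rank}\mathcal M_\sigma\ge\min(i(p),2)$. Then (5) gives
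$$2+\min(i(p),2)\le i(p),$$
so $i(p)\ge4$. ∎

## 10. The proposition

The polynomials $Q_k$ have the pairwise distinct degrees $k-m_k-1$. The columns $a=k-m_k$ therefore give a triangular invertible matrix in Lemma 9. Hence $\mathcal M_\sigma$ has rank $i(p)$ for at least
$$p-2-\sum_k(m_k-3)\ge3d+2$$
values of $\sigma$. If $6$ does not divide $d$, Lemmas 6 and 4 show that $p\notin\mathcal L_\sigma$ for one of these values. This contradicts (5). ∎
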